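\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\D}{\mathrm D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fE}{\mathfrak E}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}
\newcommand{\sw}{\mathsf w}
\newcommand{\mom}{\mathsf p}
\newcommand{\nn}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{An FBSDE Construction of the Sine-Gordon Measure\\ up to and including the Critical Point $\beta^2=8\pi$}
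\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the massive sine-Gordon measure as the terminal law of a forward-backward SDE for every $\beta^2\le8\pi$, in finite volume and at arbitrary coupling. At the critical value $\beta^2=8\pi$, a logarithmic correction to the bare coupling, with no wave function renormalization, produces a non-Gaussian, asymptotically free limit. At weak coupling we also construct the critical equation and its measure on the whole plane. The drift is the exact solution of the renormalization flow equation. We control it at large fields by a fourth-order correlation inequality and the maximum principle.
\end{abstract}

\noindent\textbf{MSC (2020).} Primary 81T08; Secondary 60H30, 81S20.

\noindent\textbf{Keywords.} Sine-Gordon model; forward-backward SDE; Polchinski equation; Kosterlitz--Thouless flow; correlation inequalities.

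\tableofcontents

\section{Introduction}

The massive sine-Gordon model is the perturbation of the two-dimensional Gaussian free field $\mu$ of mass $m>0$ given formally by
\[
\nu(\dd\varphi)\propto\exp\Big(-\lambda\int\cos\beta\varphi\Big)\mu(\dd\varphi).
\]
It is super-renormalizable for $\beta^2<8\pi$ and just renormalizable at $\beta^2=8\pi$. Meyer \cite{Mey} constructed the finite-volume measure for $\beta^2<\frac67\,8\pi$ from a stochastic equation in the scale parameter. The drift there is a truncated perturbation series, and the restriction on $\beta$ arises because the bounds on this drift become superlinear in $\nabla\varphi$.

We show that for every $\beta^2\le 8\pi$ the Hessian of the exact effective potential is small at short distances, uniformly in the field. The exact drift therefore grows at most linearly, and the stochastic equation constructs the measure. The main case is $\beta^2=8\pi$. There the effective coupling decays only logarithmically, so an estimate that loses a constant factor at each scale is of no use.

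\subsection{Outline and main results}

We work in one of two finite-volume settings:
\begin{itemize}
\item[(P)] $\Lambda=\R^2$, with a cut-off $\rho\in C_c^\infty(\R^2)$, $0\le\rho\le1$, as in \cite{Mey};
\item[(T)] $\Lambda=\R^2/R\mathbb Z^2$ with $R\ge1$, and $\rho\equiv1$.
\end{itemize}
We keep the scale decomposition of \cite{Mey},
\[
Q_t=t^{-1}\ee^{-(m^2-\Delta)/2t},\qquad \dot G_t=Q_t^2,\qquad G_t=\int_0^t\dot G_u\,\dd u,\qquad G_\infty=(m^2-\Delta)^{-1},
\]
and let $W$ be the Brownian martingale with covariance $G_t$. Put $\delta=1-\beta^2/8\pi$ and $\sw_t=\ee^{\beta^2G_t(0)/2}$, so that $\sw_t\asymp t^{1-\delta}$ for $t\ge1$. For $T<\infty$ and a bare coupling $\lambda_T$ define
\begin{equation}\label{eq:V}
V_T^T(\varphi)=\lambda_T\int_\Lambda\rho\cos\beta\varphi+c_T,\qquad
\ee^{-V_t^T(\varphi)}=\E\,\ee^{-V_T^T(\varphi+W_T-W_t)}\quad(0\le t\le T),
\end{equation}
where $c_T$ is fixed by $V_0^T(0)=0$. The regularized measure is
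\[
\nu^T(\mathcal O)=\E\big[\mathcal O(W_T)\,\ee^{-V_T^T(W_T)}\big].
\]

Our first result concerns the effective potential. It uses two seminorms at length scale $t^{-1/2}$, defined in Section~\ref{sec:notation}. The seminorm $\nn\cdot_t$ bounds derivatives of order at least two, uniformly in $\varphi$. The seminorm $\tn\cdot_t$ also bounds the first derivative, but allows polynomial growth in $\nabla\varphi$. We write $\gamma$ for Euler's constant.

\begin{theorem}\label{thm:flow}
\begin{enumerate}[(a)]
\item Let $0<\beta^2<8\pi$, $\lambda\in\R$ and $\lambda_T=\lambda\sw_T$, in setting (P) or (T). There is $t_0$ such that for $t_0\le t\le T$,
\[
\nn{V_t^T}_t\lesssim t^{-\delta},\qquad \tn{V_t^T-\lambda\sw_t\textstyle\int\rho\cos\beta\varphi}_t\lesssim t^{-2\delta}.
\]
\item Let $\beta^2=8\pi$, in setting (T). There are $t_*,\omega_*>0$, depending only on $m$, with the following property. For all $t_0\ge t_*$ and $\omega_0\in(0,\omega_*]$, and for either sign, there are bare couplings
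\[
\lambda_T=\pm\frac{\ee^\gamma}{8}\,\frac{T}{\log T}\,(1+o(1))
\]
such that, uniformly in $R$ and $t_0\le t\le T$,
\[
\nn{V_t^T}_t\lesssim\big(\omega_0^{-1}+\log(t/t_0)\big)^{-1}.
\]
\end{enumerate}
In both cases $V_t^T$ converges in $\tn\cdot_t$ as $T\to\infty$, for every $t\ge t_0$. In case (b) the limit satisfies
\begin{equation}\label{eq:AF}
V_t(\varphi)=\frac1{\log t}\Big(\pm\frac{\ee^\gamma t}{4\pi}\int\cos\beta\varphi+\frac12\int|\nabla\varphi|^2\Big)+o\Big(\frac1{\log t}\Big)\quad\text{in }\tn\cdot_t\text{ as }t\to\infty.
\end{equation}
\end{theorem}

The number $\omega_0$ is the running coupling at scale $t_0$, defined in Section~\ref{sec:critical}. Since $t_0$ is arbitrarily large, there is no restriction on the strength of the interaction at the scale of the mass or of the torus.

Let $\chi(x)=(1+|x|)^{-4}$ and $\nn\varphi_{H^{-\eta}(\chi)}=\nn{\chi(1-\Delta)^{-\eta/2}\varphi}_{L^2(\R^2)}$. Fields on the torus are regarded as periodic fields on $\R^2$.

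\begin{theorem}\label{thm:main}
In both cases of Theorem~\ref{thm:flow}, the following hold for every $\eta>0$.
\begin{enumerate}[(i)]
\item The force $F_t=-\lim_{T\to\infty}\nabla V_t^T$ exists for all $t\ge0$, and
\begin{equation}\label{eq:SDE}
X_t=\int_0^t\dot G_uF_u(X_u)\,\dd u+W_t
\end{equation}
has a unique strong solution on $[0,\infty)$. The backward component $Y_t=F_t(X_t)$ is a martingale.
\item $X_t$ converges in $H^{-\eta}(\chi)$ as $t\to\infty$, and $\nu^T$ converges weakly in $H^{-\eta}(\chi)$ to $\nu=\operatorname{Law}(X_\infty)$.
\item The measure $\nu$ is not Gaussian, except in case (a) with $\lambda\rho\equiv0$. In case (b), with $t_0$ and the sign fixed, different $\omega_0$ give different measures.
\end{enumerate}
\end{theorem}

In setting (P) this extends \cite[Theorem~1.2]{Mey} to all $\beta^2<8\pi$, with zero remainder and hence no correcting density. We also obtain a control formula in strong form.

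\begin{proposition}\label{prop:control}
In the setting of Theorem~\ref{thm:main}, for every bounded measurable $g$ on $H^{-\eta}(\chi)$,
\[
-\log\nu(\ee^{-g})=\inf_v\E\Big[g(X^v_\infty)+\frac12\int_0^\infty\nn{v_t}_{L^2}^2\dd t\Big].
\]
Here $v$ ranges over adapted square-integrable controls, and $X^v$ solves \eqref{eq:SDE} with $W_t$ replaced by $W_t+\int_0^tQ_uv_u\,\dd u$.
\end{proposition}

Finally, we remove the volume cut-off at the critical point.

\begin{theorem}\label{thm:plane}
Let $\beta^2=8\pi$ and $t_0=t_*$, and let $\omega_0$ be small enough depending on $m$. On each torus take the bare couplings of Theorem~\ref{thm:flow}(b), with a fixed sign. As $T,R\to\infty$ in any manner, the forces converge to a force $F$ on $\R^2$. For this force \eqref{eq:SDE} has a unique strong solution, and the regularized measures converge weakly in $H^{-\eta}(\chi)$ to $\operatorname{Law}(X_\infty)$. This measure is Euclidean invariant and not Gaussian.
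\end{theorem}

\begin{remark}
For $\beta^2>8\pi$ a small cosine is irrelevant \cite{DH,Fal}, so $8\pi$ is the natural end point. We prove nothing about $\beta^2>8\pi$. We also leave open the critical equation on the plane at strong coupling, and we do not prove reflection positivity.
\end{remark}

\paragraph{Organization of the article.}
Section~\ref{sec:construction} deduces Theorem~\ref{thm:main} and Proposition~\ref{prop:control} from Theorem~\ref{thm:flow}. Section~\ref{sec:flow} reduces Theorem~\ref{thm:flow} to three propositions, which are proved in Section~\ref{sec:details}. Section~\ref{sec:plane} proves Theorem~\ref{thm:plane}.

\subsection{Related work}

For $\beta^2<6\pi$, the flow equation was analysed by Bauerschmidt and Bodineau \cite{BB}, building on Brydges and Kennedy \cite{BK}. Equation \eqref{eq:SDE} was solved in that range by Bauerschmidt and Hofstetter \cite{BH} and by Gubinelli and Meyer \cite{GM}. See \cite{BBD} for the general method, including the transport of derivatives along the diffusion.

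The existence of the finite-volume measure for all $\beta^2<8\pi$ is known from the work of Pelai\v c \cite{Pel}, following Dimock and Hurd \cite{DH}, and of Bonnefont, Rajam\"aki and Vargas \cite{BRV}. Radu \cite{Rad} proved a field-uniform Hessian bound for the lattice model in that range and deduced a log-Sobolev inequality. The first estimate in Theorem~\ref{thm:flow}(a) is a continuum analogue of that bound. Field-uniform norms, the splitting into neutral and charged parts, and the gain of derivatives by Gaussian smoothing all appear in \cite{Rad}. The induction there relies on a power gain that vanishes at $8\pi$.

At $\beta^2=8\pi$, perturbative renormalizability is due to Nicol\`o and Perfetti \cite{NP}. The second-order flow is that of Kosterlitz \cite{Kos}, and Falco \cite{Fal} controlled its infrared branch rigorously. The closest work is by Bhattacharya \cite{Bha}, who constructs the asymptotically free theory without a mass term and proves, among other things, a mass gap. That construction starts from a lattice action in which both the kinetic coefficient and the activity are tuned, and uses polymer expansions with large-field regulators. Here we treat the massive measure and tune only $\lambda_T$. To our knowledge, neither a field-uniform bound on the effective potential nor a construction through \eqref{eq:SDE} was available at $8\pi$.

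Lemma~\ref{lem:ginibre} comes from Ginibre's duplication of variables \cite{Gin}, as used in \cite{FP,MMP}. Related inequalities for Gaussians on lattices are in \cite{RS}. The complex translation in Lemma~\ref{lem:free} is the usual way to contract charged terms \cite{DH,Fal}.

\subsection{Notation and assumptions}\label{sec:notation}

Implicit constants may depend on $\beta$ and $m$, and on $\lambda,\rho$ when $\beta^2<8\pi$. They never depend on the scales $t,s,T$, on the field, or on the parameters $L,K$ below. Outside Section~\ref{sec:construction} they do not depend on $R$. Constants $C_L$ may depend on $L$. On the torus $|x|$ denotes the distance to $0$.

\paragraph{Functionals.}
All functionals $U$ are smooth, even, and invariant under $\varphi\mapsto\varphi+2\pi/\beta$. The \emph{neutral part} $U^0$ is the average of $U(\cdot+c)$ over a period in $c$. The \emph{charged part} is $U^{\mathrm c}=U-U^0$.

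For $t\ge1$ let $J_t=\ee^{\Delta/4t}$ and $j_{t,x}=t^{-1}J_t\delta_x$, a Gaussian bump of width $t^{-1/2}$ and height of order one. The kernels of $U$ at scale $t$ are
\[
U_t^{(n)}(\varphi;x_1,\dots,x_n)=\D^nU(\varphi)[j_{t,x_1},\dots,j_{t,x_n}].
\]
Thus $\D^nU[J_tg_1,\dots,J_tg_n]=\int U^{(n)}_t\prod_ig_i(x_i)\,t\,\dd x_i$. In particular, integrating out one variable differentiates in the constant direction. For $s=L^2t\ge t$,
\begin{equation}\label{eq:f}
j_{t,x}=\int f(x-y)\,j_{s,y}\,s\,\dd y,\qquad f=t^{-1}J_tJ_s^{-1}\delta_0,\qquad\int f\,s\,\dd y=L^2 .
\end{equation}
Here $tf$ is a heat kernel at a time less than $1/4t$. If $L\ge2$, then $|\nabla^af(x)|\lesssim t^{a/2}\ee^{-ct|x|^2}$.

\paragraph{Weights and norms.}
Let $\jp x_t=1+\sqrt t|x|$ and $d_t(x_1,\dots,x_n)=\max_{i,j}\jp{x_i-x_j}_t$. For $\varphi=J_t\psi$ put
\[
[\varphi]_{t,x}=1+\sup_y\frac{|\nabla\psi(y)|}{\sqrt t\,\jp{y-x}_t},\qquad\text{so that}\quad[\varphi]_{t,y}\le\jp{x-y}_t[\varphi]_{t,x}.
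\]
With $\Omega_t(\varphi;x)=\jp{x_1}_1^{-\kappa}d_t(x)^{-\ell}[\varphi]_{t,x_1}^p$, define
\[
\nn U_t=\max_{2\le n\le N+3}\ \sup_{\varphi,x}\ d_t(x)^k|U_t^{(n)}(\varphi;x)|,\qquad
\tn U_t=\max_{1\le n\le N}\ \sup_{\varphi,x}\frac{|U_t^{(n)}(\varphi;x)|}{\Omega_t(\varphi;x)}.
\]
The first supremum is over all continuous $\varphi$, the second over those with $[\varphi]_{t,0}<\infty$. We write $\tn U_{t,n}$ for the term of order $n$.

We take $p=8$, and $\kappa=20$ in (P) and $\kappa=0$ in (T). Let $\theta=\delta/4$ if $\delta>0$ and $\theta=1/8$ if $\delta=0$. We fix an integer $N\ge3/\theta+4$, then $\ell$ large in terms of $N$, and then $k$ large in terms of $\ell$.

Evenness gives $\D U(0)=0$. By periodicity we may assume $|\psi(x)|\le\pi/\beta$, and then $|\psi(y)|\lesssim[\varphi]_{t,x}\jp{y-x}_t^2$. Integrating the Hessian from $0$ to $\varphi$ gives
\begin{equation}\label{eq:force}
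|U_t^{(1)}(\varphi;x)|\lesssim\nn U_t\,[\varphi]_{t,x}.
\end{equation}
In particular $\tn U_t\lesssim\nn U_t$ in setting (T).

\section{Construction of the measure for $\beta^2\le8\pi$}\label{sec:construction}

In this section we assume Theorem~\ref{thm:flow}. We also use the moment bound of Lemma~\ref{lem:transport}(a), whose proof is independent of this section. It applies because $t_0$ and $\omega_*$ are always chosen so that $\nn{V_t^T}_t$ is small for $t\ge t_0$. Constants may depend on all fixed parameters.

\subsection{The regularized measure}

Write $\cD=\partial_t+\frac12\operatorname{Tr}(\dot G_t\D^2)$ and $B_t(A,U)=\jp{\nabla A,\dot G_t\nabla U}_{L^2}$. For $T<\infty$ the potential \eqref{eq:V} has bounded derivatives of all orders and solves the flow equation
\begin{equation}\label{eq:flow}
\cD V=\tfrac12B(V,V).
\end{equation}
Hence \eqref{eq:SDE} with $F^T=-\nabla V^T$ has a unique strong solution $X^T$ on $[0,T]$. By It\^o's formula, $\ee^{-V_t^T(W_t)}$ is the stochastic exponential of $\int F^T(W)\,\dd W$. Girsanov's theorem gives
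\begin{equation}\label{eq:girsanov}
\E\,\Theta\big(X^T|_{[0,t]}\big)=\E\big[\Theta(W|_{[0,t]})\,\ee^{-V_t^T(W_t)}\big]
\end{equation}
for bounded $\Theta$. In particular $\operatorname{Law}(X_T^T)=\nu^T$. Differentiating \eqref{eq:flow} shows that $Y_t^T=F_t^T(X_t^T)$ is a martingale, with $\dd Y^T=-\D^2V^T(X^T)\,\dd W$.

If $\lambda_T\le0$, expanding the exponential in \eqref{eq:V} shows that $\ee^{-V_t^T}$ is the Fourier transform of a positive measure, so it is maximal at $0$. The shift $\varphi\mapsto\varphi+\pi/\beta$ changes the sign of $\lambda_T$. Thus
\begin{equation}\label{eq:min}
V_t^T(\varphi)\ge V_t^T(c_0),\qquad c_0=0\text{ if }\lambda_T\le0,\quad c_0=\pi/\beta\text{ otherwise}.
\end{equation}

\subsection{Removing the UV cut-off}

For $s\ge t_0$ let $E_s$ be the space of fields $J_s\psi$, $\psi\in C^1$, with norm $|\psi(0)|+\sup_y|\nabla\psi(y)|/\jp y_1$. Solutions of \eqref{eq:SDE} are understood to be continuous in $E_s$ on $[0,s]$ for every $s$, as $W$ is.

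\begin{lemma}\label{lem:coeff}
Fix $s\ge t_0$. For $t\le s\le T$ we have $\ee^{-V_t^T}\le C_s$. On bounded subsets of $E_s$, the maps $V_t^T$ and $\dot G_tF_t^T:E_s\to E_s$ are Lipschitz uniformly in $t,T$, and they converge uniformly as $T\to\infty$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:flow}, the functional $\tilde V^T=V_s^T-V_s^T(c_0)$ and its first two derivatives on $E_s$ are bounded by a fixed polynomial in the norm, and they converge uniformly on bounded sets. In (P) the weight $\jp{x_1}_1^{-20}$ makes the spatial integrals converge. Also $\tilde V^T\ge0$ by \eqref{eq:min}. Hence $\ee^{V_s^T(c_0)}=\E\,\ee^{-\tilde V^T(W_s)}$ has a positive limit.

The claims now follow by dominated convergence in
\[
\ee^{-V_t^T(\varphi)}=\E\,\ee^{-V_s^T(\varphi+W_s-W_t)}
\]
and its first two derivatives, because $\dot G_t:E_s^*\to E_s$ is bounded uniformly in $t\le s$.
\end{proof}

\begin{lemma}\label{lem:tail}
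For every $\eta>0$ there is $\eta'>0$ such that $\E\nn{\dot G_tY_t^T}_{H^{-\eta}(\chi)}\lesssim t^{-1-\eta'}$ for all large $t$ and all $T\ge t$.
\end{lemma}

\begin{proof}
By \eqref{eq:girsanov} and Lemma~\ref{lem:coeff}, $\E[X^T_{t_0}]_{t_0,x}^2\lesssim1$. Lemma~\ref{lem:transport}(a) then gives $\E[X_t^T]_{t,x}^2\lesssim1$ for all $t\ge t_0$ and all $x$. By \eqref{eq:force},
\begin{equation}\label{eq:Y}
\big(\E|J_tY_t^T(x)|^2\big)^{1/2}\lesssim t\,\nn{V_t^T}_t.
\end{equation}
In case (a) this proves the lemma with $\eta'=\delta$.

In case (b) we use the martingale property. By stationarity it suffices to work with $\mathcal N(\varphi)^2=R^{-2}\E\nn\varphi^2_{L^2(\Lambda)}$. Let $q=\sqrt t$ and $H_u=\D^2V_u^T(X_u^T)$. For $u\ge2q$,
\[
\nn{J_uH_uJ_u}_{\rm op}\lesssim u,\qquad\nn{J_u^{-1}Q_u}_{\rm op}\le u^{-1},\qquad R^{-2}\nn{J_qJ_u^{-1}}_{\rm HS}^2\lesssim q.
\]
It\^o's isometry and \eqref{eq:Y} give
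\[
\mathcal N(J_qY_t^T)^2=\mathcal N(J_qY_{2q}^T)^2+\int_{2q}^tR^{-2}\E\nn{J_qH_uQ_u}_{\rm HS}^2\dd u\lesssim qt .
\]
Splitting at frequency $\sqrt q$, we obtain
\[
\mathcal N\big((1-\Delta)^{-\eta/2}\dot G_tY_t^T\big)\lesssim t^{-2}\big(\mathcal N(J_qY_t^T)+q^{-\eta/2}\mathcal N(J_tY_t^T)\big)\lesssim t^{-5/4}+t^{-1-\eta/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) By Lemma~\ref{lem:coeff}, on $[0,s]$ equation \eqref{eq:SDE} is pathwise a locally Lipschitz ODE for $X-W$ in $E_s$. It has a unique maximal solution, which is adapted, and $X^T\to X$ uniformly up to any time before explosion. By \eqref{eq:girsanov} and $\ee^{-V_s^T}\le C_s$, the variables $\sup_{t\le s}\nn{X_t^T}_{E_s}$ are tight. This excludes explosion. The martingales $Y_t^T(j_{s,x})$ converge almost surely, and for each $t$ they are bounded in $L^2$ by \eqref{eq:Y}. So their limits are martingales.

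(ii) By Fatou's lemma, Lemma~\ref{lem:tail} also holds for $Y$. Since $W_t\to W_\infty$ in $H^{-\eta}(\chi)$, the limit $X_\infty$ exists. Moreover $X_T^T-X_t^T\to0$ in probability as $t\to\infty$, uniformly in $T\ge t$. Together with $X_t^T\to X_t$, this gives $X_T^T\to X_\infty$ in probability.

(iii) For $g\in J_t\mathcal S(\Lambda)$, the Cameron--Martin formula and Lemma~\ref{lem:coeff} give
\begin{equation}\label{eq:laplace}
\log\nu(\ee^{\varphi(g)})=\tfrac12\jp{g,G_\infty g}-V_0(G_\infty g).
\end{equation}
The same formula at finite $T$, applied to $2g$, supplies the uniform integrability.

The functionals $V_0$ and $V_t$ are continuous along bounded sequences in $E_t$ for which $\psi$ converges locally uniformly. Every element of $E_t$ is such a limit of fields $G_\infty g$, and also of Cameron--Martin vectors of $W_t$. So $\nu$ determines $V_0$ on $E_t$. Next, $\ee^{-V_0(h)}=\E\,\ee^{-V_t(h+W_t)}$, and exponentials are total in Gaussian $L^2$. Thus $V_0$ determines $V_t$ almost everywhere, and hence everywhere. In case (b), $V_{t_0}$ determines $\omega_0$.

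If $\nu$ is Gaussian, then $V_0$ is a quadratic polynomial. Being periodic, it is neutral. By the injectivity just used, $V_t$ is then neutral for all $t$. For large $t$ this contradicts the second estimate of Theorem~\ref{thm:flow}(a), or \eqref{eq:AF}.
\end{proof}

\subsection{The variational problem}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
The Bou\'e--Dupuis formula \cite{BD,Ust} states that for bounded measurable $\Theta$,
\[
-\log\E\,\ee^{-\Theta(W)}=\inf_v\E\Big[\Theta\Big(W+\int_0^\cdot Q_uv_u\dd u\Big)+\frac12\int_0^\infty\nn{v_t}_{L^2}^2\dd t\Big].
\]
Apply it to $g$ composed with the pathwise solution map $W\mapsto X_\infty$. The law of the shifted path is absolutely continuous with respect to that of $W$. The solution map is therefore defined at the shifted path, and it returns $X_\infty^v$.
\end{proof}

\section{The flow equation up to the critical point}\label{sec:flow}

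Both seminorms are invariant under $\varphi\mapsto\varphi+\pi/\beta$, so we assume $\lambda_T\le0$ in Sections~\ref{sec:flow} and~\ref{sec:details}. We write $V=V^T$. Since $T<\infty$ and the volume is finite, all seminorms below are finite, and $t\mapsto\nn{V_t}_t$ is continuous.

\subsection{Strategy for the proof of Theorem~\ref{thm:flow}}

We use the two seminorms in a bootstrap. While $\nn V$ is small, perturbation theory determines $V$ accurately in $\tn\cdot$, and in particular at $\varphi=0$. The next proposition turns information at $\varphi=0$ back into a bound for all fields.

\begin{proposition}[Large fields]\label{prop:large}
For every $C_0$ there are $K>2C_0$ and $\omega^{\rm max}>0$ with the following property. Let $1\le t_1\le T$ and let $\omega:[t_1,T]\to(0,\omega^{\rm max}]$ be non-increasing. Suppose that $\nn{V_T}_T\le C_0\omega_T$ and that for all $t\in[t_1,T]$,
\[
\int_t^T\omega_u^2\frac{\dd u}u\le C_0\omega_t,\qquad\sup_x|V_t^{(4)}(0;x)|\le C_0\omega_t,\qquad\nn{V_t}_t\le K\omega_t .
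\]
Then $\nn{V_t}_t\le\frac12K\omega_t$ on $[t_1,T]$.
\end{proposition}

The perturbative input concerns the linear equation
\begin{equation}\label{eq:lin}
\cD U=B(A,U)+S\quad\text{on }[t,s]\subset[1,\infty),\qquad\nn{A_u}_u\le\varepsilon\le\varepsilon_0,
\end{equation}
where $\varepsilon_0$ is a small constant. If $V$ and $\tilde V$ solve \eqref{eq:flow}, then $U=V-\tilde V$ solves \eqref{eq:lin} with $A=\frac12(V+\tilde V)$ and $S=0$. The choice $\tilde V=0$ is allowed.

\begin{proposition}\label{prop:sub}
If $\beta^2<8\pi$, solutions of \eqref{eq:lin} satisfy
\[
\tn{U_t}_t\lesssim(s/t)^{3\delta/2}\tn{U_s}_s+\sup_{u\in[t,s]}(u/t)^{3\delta/2}\,u\tn{S_u}_u .
\]
\end{proposition}

For $\beta^2=8\pi$ we work in (T), with functionals invariant under translations and under the rotation by $\pi/2$. Here $\partial_t\log\sw_t=t^{-1}+O(t^{-2})$, so there is $\alpha\asymp1$ with $\alpha\sw_t=\frac{\ee^\gamma}{4\pi}t\,(1+O(t^{-1}))$. The two marginal functionals are
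\[
\bc_t(\varphi)=-\alpha\sw_t\int\cos\beta\varphi,\qquad\bk(\varphi)=\frac12\int|\nabla\varphi|^2 .
\]
We put $P_t(z,\sigma)=z\bc_t+\sigma\bk$. Up to additive constants, which we ignore from now on, $\cD\bc=\cD\bk=0$.

To extract the couplings of a functional $U$ at scale $t$, let $\bar U=\E\,U(\cdot+W_t)$ and $\mom=2\pi/R$. Define $\pi_tU=(z,\sigma)$ as follows:
\begin{itemize}
\item $\alpha\beta z$ is the coefficient of $\sin\beta c$ in the Fourier series of $c\mapsto\D\bar U(c)[j_{1,0}]$;
\item $\sigma\mom^2$ is the Fourier multiplier of $\D^2\bar U^0(0)$ at the momentum $(\mom,0)$.
\end{itemize}
Then $\pi_tP_t=\mathrm{id}$, and It\^o's formula gives the exact identity
\begin{equation}\label{eq:exact}
\partial_t(\pi_tU_t)=\pi_t(\cD U_t).
\end{equation}

\begin{proposition}\label{prop:crit}
Let $\beta^2=8\pi$ and $t\ge1$.
\begin{enumerate}[(i)]
\item $|\pi_tU|\lesssim\tn U_t$ and $t|\pi_tB_t(A,U)|\lesssim\tn A_t\tn U_t$.
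\item If $U$ solves \eqref{eq:lin} with $S=0$, then $r=U-P\pi U$ satisfies
\[
\tn{r_t}_t\lesssim\tn{r_s}_s+\varepsilon\sup_{u\in[t,s]}\tn{U_u}_u .
\]
\item For $g=(z,\sigma)$ and $\tilde g=(\tilde z,\tilde\sigma)$,
\[
-t\,\pi_tB_t(P_tg,P_t\tilde g)=(z\tilde\sigma+\tilde z\sigma,\ 2z\tilde z)+O(t^{-1/2}|g||\tilde g|).
\]
\end{enumerate}
\end{proposition}

\subsection{The subcritical flow}

\begin{proof}[Proof of Theorem~\ref{thm:flow} in case (a)]
Let $\omega_t=t^{-\delta}$ and $V_t^{[1]}=\lambda\sw_t\int\rho\cos\beta\varphi$. Then $\cD V^{[1]}=0$. The kernels of $V^{[1]}_t$ are $O(\omega_t)$, with Gaussian decay in $d_t$ and away from $\operatorname{supp}\rho$.

Suppose $\nn{V_t}_t\le K\omega_t$ on $[t_1,T]$, where $t_1\ge t_0$. The remainder $r=V-V^{[1]}$ solves \eqref{eq:lin} with $A=V/2$, $S=B(A,V^{[1]})$ and $r_T=0$. By \eqref{eq:force}, $u\tn{S_u}_u\lesssim K\omega_u^2$. Proposition~\ref{prop:sub} gives $\tn{r_t}_t\lesssim K\omega_t^2$.

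If $t_0$ is large in terms of $K$, the hypotheses of Proposition~\ref{prop:large} thus hold with a constant $C_0$ independent of $K$. Take $K$ from that proposition. By continuity, $\nn{V_t}_t\le K\omega_t$ on all of $[t_0,T]$, and both estimates follow.

For $\tilde T>T$ we have $\tn{V_T^T-V_T^{\tilde T}}_T\lesssim T^{-2\delta}$. By Proposition~\ref{prop:sub}, $\tn{V_t^T-V_t^{\tilde T}}_t\lesssim T^{-\delta/2}$.
\end{proof}

\subsection{The critical flow}\label{sec:critical}

\begin{proof}[Proof of Theorem~\ref{thm:flow} in case (b)]
Let $V_T=z_T\bc_T$ with $z_T>0$. Write
\[
(z_t,\sigma_t)=\pi_tV_t,\qquad r_t=V_t-P_t(z_t,\sigma_t),\qquad\omega=z+\sigma,\qquad v=z-\sigma .
\]
A prime denotes $-t\partial_t$, the derivative towards the infrared.

\emph{Step 1: the bootstrap.} Suppose that on $[t_1,T]\subset[t_*,\infty)$ we have $\omega\le\omega_*$ and
\begin{equation}\label{eq:boot}
\nn{V_t}_t\le K\omega_t,\qquad-\tfrac12z_t\le\sigma_t\le2z_t,\qquad\sup_{[t,T]}\omega\le2\omega_t .
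\end{equation}
Then $\omega/3\le z\le2\omega$. As $r_T=0$, Proposition~\ref{prop:crit}(ii) gives $\tn{r_t}_t\lesssim K^2\omega_t^2$. Let $\tau_t=K^2\omega_t+t^{-1/2}$. Once $K$ is fixed, we make $\tau$ as small as needed by the choice of $\omega_*$ and $t_*$. By \eqref{eq:exact} and Proposition~\ref{prop:crit}(i),(iii),
\begin{equation}\label{eq:KT}
z'=z\sigma+O(\tau\omega^2),\qquad\sigma'=z^2+O(\tau\omega^2).
\end{equation}
Hence $\sigma\ge0$ and $\frac14\omega^2\le\omega'\le3\omega^2$. So $\omega$ is decreasing in $t$, and $\int_t^T\omega_u^2\,\dd u/u\le4\omega_t$. Moreover $(z^2-\sigma^2)'=O(\tau\omega^3)$, which integrates to
\begin{equation}\label{eq:invariant}
|\omega_tv_t-z_T^2|\lesssim\tau_t\omega_t^2 .
\end{equation}
In particular $\sigma\le\frac32z$.

Finally, $|V_t^{(4)}(0;x)|\lesssim z_t+\tn{r_t}_t\lesssim\omega_t$, with a constant independent of $K$. Take $K$ from Proposition~\ref{prop:large}. Then $\nn{V_t}_t\le\frac12K\omega_t$. All inequalities in \eqref{eq:boot} are thus strict, as they are at $t=T$. By continuity they hold as long as $\omega\le\omega_*$ and $t\ge t_*$.

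\emph{Step 2: the bare coupling.} For fixed $T>t_0$, the quantity $\max_{[t_0,T]}\omega$ is continuous in $z_T$. It vanishes at $z_T=0$ and is at least $z_T$. Let $z_T$ be the smallest value for which it equals $\omega_0$, and put $\lambda_T=-\alpha\sw_Tz_T$. By Step~1,
\begin{equation}\label{eq:omega}
\omega_{t_0}=\omega_0,\qquad\tfrac14\log(t/t_0)\le\omega_t^{-1}-\omega_0^{-1}\le3\log(t/t_0).
\end{equation}
This gives the bound on $\nn{V_t}_t$ and shows that $z_T\to0$.

By \eqref{eq:KT} and \eqref{eq:invariant}, $\sigma'=(\sigma^2+z_T^2)(1+O(\tau))$. Since $(\log\omega)'\asymp\omega$, we have $\int_{t_0}^T\tau_u\,\dd u/u=O(\log z_T^{-1})$. Therefore
\[
\arctan(\sigma_{t_0}/z_T)=z_T\log(T/t_0)+O(z_T\log z_T^{-1}).
\]
By \eqref{eq:invariant}, $\sigma_{t_0}$ stays bounded away from zero, so the left side tends to $\pi/2$. Thus $z_T\sim\pi/(2\log T)$ and $|\lambda_T|\sim\ee^\gamma T/(8\log T)$.

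\emph{Step 3: convergence.} Let $\tilde V$ be the solution with cut-off $\tilde T$ and the same $\omega_0$, and fix $s>t_0$. Put $\tau_*=K^2\omega_*+t_*^{-1/2}$. For large $T$ and $\tilde T$, \eqref{eq:invariant} and \eqref{eq:omega} give $|v|\lesssim\tau_*\omega$ and $|\tilde v|\lesssim\tau_*\tilde\omega$ on $[t_0,s]$. Set
\begin{gather*}
U=V-\tilde V,\qquad a=\omega-\tilde\omega,\qquad b=v-\tilde v,\qquad\bar\omega=\tfrac12(\omega+\tilde\omega),\\
m_1=\sup_{[t_0,s]}(|a|+|b|),\qquad m_2=\sup_{t\in[t_0,s]}\tn{r_t-\tilde r_t}_t .
\end{gather*}
In the variables $(\omega,v)$ the quadratic part of \eqref{eq:KT} reads $\omega'=\frac12\omega(\omega+v)$ and $v'=-\frac12v(\omega+v)$. Apply \eqref{eq:exact} and Proposition~\ref{prop:crit}(i),(iii) to $\cD U=B(\frac12(V+\tilde V),U)$. This gives
\[
a'=\bar\omega a+\tfrac12\bar\omega b+E_1,\qquad b'=-\tfrac12\bar\omega b+E_2,\qquad|E_i|\lesssim\bar\omega(\tau_*m_1+m_2).
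\]
We integrate the equation for $b$ downwards from $s$, and the equation for $a$ upwards from $t_0$, where $a$ vanishes. Each is damped in its direction of integration, at a rate comparable to $\bar\omega$. Hence
\[
\sup|b|\le|b_s|+C(\tau_*m_1+m_2),\qquad\sup|a|\le\tfrac12\sup|b|+C(\tau_*m_1+m_2).
\]
Proposition~\ref{prop:crit}(ii) gives $m_2\lesssim\tn{U_s}_s+K\omega_*(m_1+m_2)$. As $\tau_*$ is small, these three bounds imply
\begin{equation}\label{eq:compare}
\sup_{t\in[t_0,s]}\tn{U_t}_t\lesssim m_1+m_2\lesssim\tn{U_s}_s\lesssim\frac K{\log(s/t_0)} .
\end{equation}
Since $s$ is arbitrary, $V_t^T$ is Cauchy in $\tn\cdot_t$.

In the limit, \eqref{eq:invariant} reads $|v|\lesssim\tau\omega$. The integrated form of \eqref{eq:KT} then gives $\omega_t\sim2/\log t$ and $z_t\sim\sigma_t\sim1/\log t$. Together with the bound on $r$, this is \eqref{eq:AF}.
\end{proof}

\section{Details for the flow equation}\label{sec:details}

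\subsection{Transport along the diffusion}

Let $U$ solve \eqref{eq:lin} on $[t,s]$, with $s=L^2t$. Let
\[
\dd X_u=-\dot G_u\nabla A_u(X_u)\,\dd u+\dd W_u,\quad X_t=\varphi,\qquad\fE=\varepsilon\tn{U_s}_s+\sup_uu\tn{S_u}_u .
\]

\begin{lemma}\label{lem:transport}
\begin{enumerate}[(a)]
\item For every $q<\infty$, $(\E[X_s]_{s,x}^q)^{1/q}\lesssim1+L^{-2/3}[\varphi]_{t,x}$.
\item We have $\tn{U_t}_t\le C_L(\tn{U_s}_s+\fE)$. For $n\le N$ and $u\in[t,s]$,
\[
\big|U_t^{(n)}(\varphi;x)-\E\,\D^nU_u(X_u)[j_{t,x_1},\dots,j_{t,x_n}]\big|\le C_L\fE\,\Omega_t(\varphi;x).
\]
\item If $s=4t$ and $2\le n\le N$, then
\[
|U_t^{(n)}(\varphi;x)|\lesssim(\tn{U_s}_{s,n-1}+\fE)\,\Omega_t(\varphi;x_1,\dots,x_{n-1}).
\]
\item Let $V$ solve \eqref{eq:flow} with $\nn{V_u}_u\le\varepsilon$, and define $X$ with $A=V$. Then $V$ satisfies (b) for $2\le n\le N+3$ and (c) for $3\le n\le N+3$, with $\nn\cdot$, $d_t^{-k}$ and $\varepsilon^2$ in place of $\tn\cdot$, $\Omega_t$ and $\fE$.
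\end{enumerate}
\end{lemma}

\begin{proof}
(a) The field $J_s^{-1}(W_s-W_t)$ is stationary and Gaussian, and its derivatives of order $a\ge1$ have variance $O(s^a)$. Sobolev's inequality on boxes of side $s^{-1/2}$, summed over the boxes, shows that $[W_s-W_t]_{s,x}$ has bounded moments. By \eqref{eq:force},
\[
|\nabla J_s^{-1}\dot G_u\nabla A_u(X_u)(y)|\lesssim\varepsilon u^{-1/2}[X_u]_{u,y}.
\]
Therefore
\[
[X_s]_{s,x}\lesssim[W_s-W_t]_{s,x}+\sqrt{t/s}\,[\varphi]_{t,x}+\varepsilon\int_t^s\sqrt{u/s}\,[X_u]_{u,x}\frac{\dd u}u .
\]
Gr\"onwall's lemma bounds the $L^q$ norm by a multiple of $1+(t/s)^{1/2-C\varepsilon}[\varphi]_{t,x}$. It suffices to take $C\varepsilon_0\le1/6$.

(b) For $I\subset\{1,\dots,n\}$, let $\D_I$ denote differentiation in the directions $j_{t,x_i}$, $i\in I$. Put $\Phi_u=\D_{\{1,\dots,n\}}U_u$. Differentiating \eqref{eq:lin} and applying It\^o's formula gives
\begin{equation}\label{eq:ito}
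\dd\Phi_u(X_u)=\Big(\D_{\{1,\dots,n\}}S_u+\sum_{I\ne\emptyset}B_u(\D_IA_u,\D_{I^c}U_u)\Big)(X_u)\,\dd u+\jp{\nabla\Phi_u(X_u),\dd W_u}.
\end{equation}
The term containing the unbounded force $\nabla A$ has been absorbed by the drift of $X$. In terms of kernels,
\begin{equation}\label{eq:Bkernel}
uB_u(A,U)=\iint A_u^{(1)}(y)\,\mathsf g(y-y')\,U_u^{(1)}(y')\,u\dd y\,u\dd y',\qquad0\le\mathsf g(y)\lesssim\ee^{-cu|y|^2}.
\end{equation}
We use $d_u(x)\le d_u(x_I,y)\jp{y-y'}_ud_u(x_{I^c},y')$. If $1\in I$, we also move the base point of the weights from $y'$ to $x_1$, at the cost $\jp{x_1-y'}_u^{p+\kappa}$. The spare decay of the kernels of $A$ and of $\mathsf g$ pays for this and for the integrals.

Now pass from scale $u$ to scale $t$ by \eqref{eq:f}. In doing so we apply (a) at each integration point first, and only afterwards move the base point of $[\varphi]_{t,\cdot}$ to $x_1$, using the decay of $f$. It follows that the drift in \eqref{eq:ito} has $L^2(\mathbb P)$ norm at most
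\[
C_Lu^{-1}\big(\varepsilon\tn{U_u}_u+u\tn{S_u}_u\big)\Omega_t(\varphi;x).
\]
In the same way, $\Phi_s(X_s)$ has $L^2(\mathbb P)$ norm at most $C_L\tn{U_s}_{s,n}\Omega_t(\varphi;x)$. Taking expectations and using Gr\"onwall's lemma proves both claims.

(c) Apply \eqref{eq:ito} to $\Phi=\D_{\{1,\dots,n-1\}}U$. It\^o's isometry and the two $L^2$ bounds give
\[
\Big(\int_t^{4t}\E\nn{Q_u\nabla\Phi_u(X_u)}_{L^2}^2\dd u\Big)^{1/2}\lesssim(\tn{U_s}_{s,n-1}+\fE)\,\Omega_t(\varphi;x_1,\dots,x_{n-1}).
\]
For $u\in[3t,4t]$ we have $\nn{Q_u^{-1}j_{t,x_n}}_{L^2}^2\lesssim t$, and so $|\D\Phi_u[j_{t,x_n}]|^2\lesssim t\nn{Q_u\nabla\Phi_u}_{L^2}^2$. Now average (b) over $u\in[3t,4t]$.

(d) For $V$, the sum in \eqref{eq:ito} becomes $\frac12\sum B(\D_IV,\D_{I^c}V)$ with both $I$ and $I^c$ non-empty. Only derivatives of orders $2,\dots,n$ occur. One of the three distances $d_u(x_I,y)$, $\jp{y-y'}_u$, $d_u(x_{I^c},y')$ is at least $d_u(x)/3$. The corresponding factor gives $d_u(x)^{-k}$, and the other two make the integrals converge. The rest is unchanged.
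\end{proof}

Let $\cL_{t,s}U=\E\,U(\cdot+W_s-W_t)$ be the free flow. The next lemma reduces estimates in $\tn\cdot$ to estimates on the force of $\cL_{t,s}U$ at moderate fields, measured by
\[
\{U\}_{t,L}=\sup\big\{|U_t^{(1)}(\varphi;x)|/\Omega_t(\varphi;x):\ [\varphi]_{t,x}\le L^{1/2}\big\}.
\]

\begin{lemma}\label{lem:reduce}
Let $L$ be large, $s=L^2t$ and $t'=4^{-N-1}t\ge1$. If $U$ solves \eqref{eq:lin} on $[t',s]$, then
\begin{equation}\label{eq:reduce1}
\tn{U_{t'}}_{t'}\lesssim(\log L)^\ell\{\cL_{t,s}U_s\}_{t,L}+L^{-1}\tn{U_s}_s+C_L\fE .
\end{equation}
If $V$ solves \eqref{eq:flow} and $\nn{V_u}_u\le\varepsilon$ on $[t',s]$, then
\begin{equation}\label{eq:reduce2}
\nn{V_{t'}}_{t'}\lesssim(\log L)^k\sup_{\varphi,x}|V_t^{(2)}(\varphi;x)|+L^{-1}\varepsilon+C_L\varepsilon^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Order one, at time $t$.} If $[\varphi]_{t,x}\le L^{1/2}$, use
\[
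U_t=\cL_{t,s}U_s-\int_t^s\cL_{t,u}\big(B_u(A_u,U_u)+S_u\big)\dd u .
\]
By \eqref{eq:force}, the force of $B(A,U)$ carries one extra power of $[\varphi]$, which here costs only $C_L$. If $[\varphi]_{t,x}>L^{1/2}$, Lemma~\ref{lem:transport}(a),(b) and \eqref{eq:f} give
\[
|U_t^{(1)}(\varphi;x)|\lesssim(L^{2-p/2}\tn{U_s}_s+C_L\fE)\,\Omega_t(\varphi;x).
\]
Thus $\tn{U_t}_{t,1}\lesssim\{\cL_{t,s}U_s\}_{t,L}+L^{-2}\tn{U_s}_s+C_L\fE$.

\emph{Order two, at time $t/4$.} Let $d=d_{t/4}(x_1,x_2)$. If $d\le\log L$, use Lemma~\ref{lem:transport}(c) and lose a factor $(\log L)^\ell$. If $d>\log L$, use Lemma~\ref{lem:transport}(b) with $u=s$, and \eqref{eq:f}. In the resulting integral either $|y_1-y_2|\ge|x_1-x_2|/2$, or $|x_i-y_i|\ge|x_1-x_2|/4$ for some $i$. This yields the factor
\[
L^4\big((Ld)^{-\ell}+\ee^{-cd^2}\big)\lesssim L^{-1}d^{-\ell}.
\]

\emph{Higher orders.} For $n\ge3$, label the points so that $x_2$ is farthest from $x_1$. Then $d(x_1,\dots,x_n)\le2d(x_1,\dots,x_{n-1})$. So Lemma~\ref{lem:transport}(c) gains one order each time the scale is divided by $4$. Lemma~\ref{lem:transport}(b) carries each order to time $t'$. This proves \eqref{eq:reduce1}.

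For \eqref{eq:reduce2}, start with order two at time $t$. Use the supremum for $d\le\log L$ and the same tail estimate for $d>\log L$. Then continue with Lemma~\ref{lem:transport}(d).
\end{proof}

\subsection{Large fields}

The following inequality concerns the fourth derivative. This matters at the critical point, because the fourth derivative does not see the marginal term $\bk$.

\begin{lemma}\label{lem:ginibre}
If $\lambda_T\le0$, then for all $t\le T$ and all continuous $\varphi,h$,
\[
\D^4V_t(\varphi)[h^{\otimes4}]+\D^4V_t(0)[h^{\otimes4}]\le2\big(\D^2V_t(0)[h,h]-\D^2V_t(\varphi)[h,h]\big)^2 .
\]
\end{lemma}

\begin{proof}
Let $Z=\ee^{c_T-V_t}$. Let $\zeta,\zeta'$ be independent copies of $W_T-W_t$. Then $\zeta_\pm=\frac12(\zeta\pm\zeta')$ are independent and identically distributed, and
\[
Z(g_1+g_2)Z(g_1-g_2)=\E\exp\Big(2|\lambda_T|\int\rho\cos\beta(g_1+\zeta_+)\cos\beta(g_2+\zeta_-)\Big).
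\]
Expanding the exponential shows that this is a positive semidefinite kernel in $(g_1,g_2)$. Take $g_1=\varphi/2+ah$ and $g_2=\varphi/2+bh$. Then
\[
\mathsf k(a,b)=Z(\varphi+(a+b)h)\,Z((a-b)h)
\]
is a positive semidefinite kernel on $\R\times\R$. So is $\tilde{\mathsf k}(a,b)=\mathsf k(a,b)\mathsf k(0,0)/(\mathsf k(a,0)\mathsf k(0,b))$. Since $\log\tilde{\mathsf k}$ vanishes on both axes, at the origin we have
\[
0\le\partial_a^2\partial_b^2\tilde{\mathsf k}=\partial_a^2\partial_b^2\log\mathsf k+2(\partial_a\partial_b\log\mathsf k)^2 .
\]
This is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Constants may depend on $C_0$. We choose $K$ large, and then $\omega^{\rm max}$ small in terms of $K$. Put $\varepsilon_t=K\omega_t$. Averaging \eqref{eq:flow} over constant shifts gives
\begin{equation}\label{eq:neutral}
\cD V^0=\tfrac12B(V^0,V^0)+S,\qquad S=\tfrac12B(V^{\mathrm c},V^{\mathrm c})^0 .
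\end{equation}
A periodic function with mean zero is bounded by the $L^1$ norm of its derivative. Hence $|V_u^{\mathrm c,(1)}|\lesssim\varepsilon_u$, and $u|S_u^{(n)}|\lesssim\varepsilon_u^2$ for $n\le4$. Let $X$ be the diffusion with $A=V^0$. As in Lemma~\ref{lem:transport}(d), for $n=2,4$ and $t\le s\le\min(L^2t,T)$,
\begin{equation}\label{eq:V0transport}
V_t^{0,(n)}(\varphi;x)=\E\,\D^nV_s^0(X_s)[j_{t,x_1},\dots,j_{t,x_n}]+O(C_L\varepsilon_t^2).
\end{equation}

\emph{Step 1: the neutral fourth derivative.} Take $L=K$. If $L^2t>T$, use \eqref{eq:V0transport} with $s=T$, where $V_T^0=0$. Otherwise take $s=L^2t$ and insert \eqref{eq:f}. By neutrality we may replace $f(x_i-y_i)$ by $f(x_i-y_i)-f(x_i-y_1)$ for $i=2,3,4$. Each of these differences is $O(L^{-1}\jp{y_i-y_1}_s)$, so the expectation is $O(L^2L^{-3}\varepsilon_t)$. In both cases
\[
\sup_{\varphi,x}|V_t^{0,(4)}|\lesssim K^{-1}\varepsilon_t+C_K\varepsilon_t^2\lesssim\omega_t .
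\]

\emph{Step 2: the charged part.} Let $h=\sum_{i=1}^4\pm j_{t,x_i}$. By Lemma~\ref{lem:ginibre}, the periodic function $c\mapsto\D^4V_t(\varphi+c)[h^{\otimes4}]$ is at most $C(\omega_t+\varepsilon_t^2)\lesssim\omega_t$. By Step~1 its mean is $O(\omega_t)$. Hence its $L^1$ norm is $O(\omega_t)$. By polarization and the assumed bound on $\nn{V_t}_t$,
\[
\int_0^{2\pi/\beta}|V_t^{\mathrm c,(4)}(\varphi+c;x)|\,\dd c\lesssim\min\big(\omega_t,K\omega_td_t^{-k}\big)\le K^{1/4}\omega_td_t^{-k/4}.
\]
Integrating out $4-n$ variables bounds the $L^1$ norm of $\partial_c^{4-n}V_t^{\mathrm c,(n)}(\varphi+c)$. As $V_t^{\mathrm c,(n)}(\varphi+c)$ has mean zero in $c$, we obtain
\begin{equation}\label{eq:charged}
|V_t^{\mathrm c,(n)}(\varphi;x)|\lesssim K^{1/4}\omega_td_t^{-10},\qquad n=1,2,3 .
\end{equation}

\emph{Step 3: the neutral Hessian.} By \eqref{eq:charged} and \eqref{eq:Bkernel}, $u|S_u^{(2)}|\lesssim K^{1/2}\omega_u^2d_u^{-5}$. This kernel is symmetric and integrates to zero in each variable. So for $h=J_ug$,
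\begin{equation}\label{eq:Sform}
|\D^2S_u[h,h]|=\frac12\Big|\iint S_u^{(2)}(x,y)(g(x)-g(y))^2\,u\dd x\,u\dd y\Big|\le\frac{CK^{1/2}\omega_u^2}u\nn{\nabla J_u^{-1}h}_{L^2}^2 .
\end{equation}
Let $\mathsf b_t=\int_t^TCK^{1/2}\omega_u^2\,\dd u/u\lesssim K^{1/2}\omega_t$. We may assume $\mathsf b_t\le\frac12$. Let $H_u=\D^2V_u^0(X_u)$, so that $H_T=0$. It\^o's formula and \eqref{eq:neutral} give
\[
H_t[h,h]=-\E\int_t^T\big(\nn{Q_uH_uh}_{L^2}^2+\D^2S_u[h,h]\big)\dd u\le\mathsf b_t\nn{\nabla J_t^{-1}h}_{L^2}^2 .
\]
For the lower bound, let $\partial_uh_u=-\dot G_uH_uh_u$ with $h_t=h$, and put $I=\int_t^T\nn{Q_uH_uh_u}_{L^2}^2\dd u$. It\^o's formula for $H_u[h_u,h_u]$ now gives
\[
H_t[h,h]=\E\Big[I-\int_t^T\D^2S_u[h_u,h_u]\,\dd u\Big].
\]
As $-\Delta J_u^{-2}G_u\le1$, the Cauchy--Schwarz inequality in Fourier space yields $\nn{\nabla J_u^{-1}(h_u-h)}_{L^2}^2\le I$. By \eqref{eq:Sform}, the integral is at most $2\mathsf b_t(\nn{\nabla J_t^{-1}h}_{L^2}^2+I)$. Thus
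\[
|H_t[h,h]|\le2\mathsf b_t\nn{\nabla J_t^{-1}h}_{L^2}^2 .
\]
Apply this at time $2t$ to $h=j_{t,x}\pm j_{t,y}$, for which $\nn{\nabla J_{2t}^{-1}h}_{L^2}\lesssim1$. With \eqref{eq:V0transport} and \eqref{eq:charged} we get
\[
\sup_{\varphi,x}|V_t^{(2)}|\lesssim K^{1/2}\omega_t\qquad(2t\le T).
\]

\emph{Step 4: conclusion.} Fix $L$, now independent of $K$, so that the middle term in \eqref{eq:reduce2} contributes at most $\varepsilon/4$. If $4^{N+1}L^2t'\le T$, then \eqref{eq:reduce2} gives
\[
\nn{V_{t'}}_{t'}\le\big(CK^{1/2}+\tfrac14K+CK^2\omega^{\rm max}\big)\omega_{t'} .
\]
Otherwise Lemma~\ref{lem:transport}(d) gives $\nn{V_{t'}}_{t'}\le C(\omega_T+\varepsilon_{t'}^2)$. Both bounds are at most $\frac12K\omega_{t'}$ for our choice of $K$ and $\omega^{\rm max}$.
\end{proof}

\subsection{The free flow}

\begin{lemma}\label{lem:free}
Let $t\ge1$, let $L$ be large, $s=L^2t$ and $\tn U_s\le1$. Then $\{\cL_{t,s}U\}_{t,L}\lesssim L^{2\delta+2\theta}$. If $\beta^2=8\pi$, there is $g\in\R^2$ such that
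\[
|g|\lesssim L^{1/4},\qquad\{\cL_{t,s}U-P_tg\}_{t,L}\lesssim L^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $[\varphi]_{t,x}\le L^{1/2}$. Write $\varphi=J_s\psi$, $\zeta=W_s-W_t$ and $\mu_y=L^{-1}[\varphi]_{t,y}$. Then
\begin{equation}\label{eq:psi}
\begin{aligned}
|\psi(y')-\psi(y)|&\lesssim\mu_y\jp{y'-y}_s^2,\\
|\psi(y')-\psi(y)-\nabla\psi(y)\cdot(y'-y)|&\lesssim L^{-1}\mu_y\jp{y'-y}_s^3 .
\end{aligned}
\end{equation}
We suppress the weight $\jp x_1^{-\kappa}$ and fixed powers of $\jp{x-y}_t$, which are absorbed by the decay of $f(x-y)$. In this sense $\mu_y\le L^{-1/2}$.

\emph{Charged part.} By \eqref{eq:f}, its force is
\[
\int f(x-y)\,\E\,U_s^{\mathrm c,(1)}(\varphi+\zeta;y)\,s\,\dd y .
\]
Let $s'=L^{-2\theta}s$ and $\Phi=\E\,U_s^{\mathrm c,(1)}(\cdot+W_s-W_{s'};y)$. The derivatives of $\Phi$ obey the same kernel bounds as those of $U_s^{(1)}(\cdot;y)$. Put $\xi=J_s^{-1}(W_{s'}-W_t)$ and
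\[
c=\psi(y)+\xi(y),\qquad h_1=\psi-\psi(y),\qquad h_2=\xi-\xi(y).
\]
We have to estimate $\E\,\Phi(c+J_s(h_1+h_2))$. Here $|h_2(y')|\le L^{-\theta}\Xi\jp{y'-y}_s^2$, where $\Xi$ has bounded moments.

Expand around the constant field $c$ to order $n_0=\lceil3/\theta\rceil$. The remainder has expectation $O(L^{-3})$. Since $\Phi$ has mean zero under constant shifts, the term of order $n<n_0$ has an absolutely convergent Fourier series
\[
\sum_{q\ne0}\ee^{iq\beta c}\,\Phi_{n,q}[(h_1+h_2)^{\otimes n}].
\]
The $n$-linear forms $\Phi_{n,q}$ have kernels $O(d_s^{-\ell})$, uniformly in $q$.

Let $\Gamma=\operatorname{Cov}(\xi(\cdot),\xi(y))$. For a polynomial $\mathsf P$,
\[
\E\big[\ee^{iq\beta\xi(y)}\mathsf P(\xi)\big]=\ee^{-q^2\beta^2\Gamma(y)/2}\,\E\,\mathsf P(\xi+iq\beta\Gamma).
\]
We have $|\Gamma(y')-\Gamma(y)|\lesssim\jp{y'-y}_s$, so the translation costs only a factor $C|q|^n$. Moreover,
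\[
\ee^{-\beta^2\Gamma(y)/2}\le\sw_t/\sw_{s'}\lesssim L^{-2(1-\theta)(1-\delta)}.
\]
Summing over $q$ and integrating over $y$, the charged force is $O(L^{2\delta+2\theta})$.

Now let $\delta=0$ and $\theta=1/8$. Before the $y$-integration, the terms with $|q|\ge2$ are $O(L^{-7})$, and the terms containing $h_1$ are $O(L^{-7/4}\mu_y)$. By translation invariance, the remaining terms add up to $a_1\sin\beta\psi(y)+a_2\cos\beta\psi(y)$, with constants $a_i=O(L^{-7/4})$. The force is odd in $\varphi$, so taking odd parts removes $a_2$. By \eqref{eq:psi},
\[
\int f(x-y)\sin\beta\psi(y)\,s\,\dd y=L^2\int j_{t,x}\sin\beta\varphi\;t\,\dd y+O(L[\varphi]_{t,x}).
\]
Hence the charged force equals that of $z\bc_t$ up to $O(L^{-3/4}[\varphi]_{t,x})$, for some $z=O(L^{1/4})$.

\emph{Neutral part.} The functional $\cL_{t,s}U^0$ is even. Its Hessian kernel at scale $s$,
\[
H(\varphi;y,y')=\E\,U_s^{0,(2)}(\varphi+\zeta;y,y'),
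\]
is symmetric and integrates to zero in each variable. Its force is therefore
\[
-\frac12\int_0^1\dd\vartheta\iint H(\vartheta\varphi;y,y')\big(f(x-y)-f(x-y')\big)\big(\psi(y)-\psi(y')\big)\,s\dd y\,s\dd y' .
\]
The $y$-integration costs $L^2$. The two differences gain $L^{-1}$ and $\mu_y$, up to powers of $\jp{y-y'}_s$ which the decay of $H$ absorbs. So this force is $O([\varphi]_{t,x})$, which completes the proof of the first claim.

For $\delta=0$, replace $H(\vartheta\varphi)$ by $H(0)$. By neutrality, the derivative of $H$ in the direction $\varphi$ involves only $\psi-\psi(y)$, so the error has an extra factor $\mu_y$. Next replace both differences by their linear Taylor terms. This error has an extra factor $L^{-1}$. The kernel $H(0;y,y')$ depends only on $y-y'$ and is invariant under the rotation by $\pi/2$, so its matrix of second moments is scalar. The neutral force is thus
\[
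\sigma\int\nabla_y\big(f(x-y)\big)\cdot\nabla\psi(y)\,\dd y+O(L^{-1}[\varphi]_{t,x}^2),\qquad\sigma=O(1).
\]
The integral equals $\D\bk(\varphi)[j_{t,x}]+O(L^{-1}[\varphi]_{t,x})$. Take $g=(z,\sigma)$.
\end{proof}

\subsection{The linearized flow}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
We have $2\delta+2\theta<8\delta/3$. Combine \eqref{eq:reduce1} with Lemma~\ref{lem:free}, fix $M=4^{N+1}L^2$ large, and then take $\varepsilon_0$ small. This gives
\[
\tn{U_u}_u\le M^{4\delta/3}\tn{U_{Mu}}_{Mu}+C\sup_{u'\in[u,Mu]}u'\tn{S_{u'}}_{u'} .
\]
Iterate, and use Lemma~\ref{lem:transport}(b) for the last incomplete step. Since $4\delta/3<3\delta/2$, the source terms form a convergent geometric series.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}(i),(ii)]
Apply \eqref{eq:reduce1} with $A=S=0$ to $\cL_{u,s}U-P_ug$, where $g$ is given by Lemma~\ref{lem:free}. For a fixed large $M$ we obtain
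\[
\cL_{s/M,s}U=P_{s/M}g_1+U_1,\qquad|g_1|\lesssim\tn U_s,\qquad\tn{U_1}_{s/M}\le M^{-1/4}\tn U_s .
\]
Repeating this with $U_1$ gives $g_2,U_2$, and so on. Since $\pi_t\cL_{t,s}=\pi_s$,
\begin{equation}\label{eq:telescope}
\pi_sU=g_1+\dots+g_i+\pi_{s/M^i}U_i .
\end{equation}
For $t\in[1,M]$ the bound $|\pi_tU|\lesssim\tn U_t$ follows from the definition. Indeed $W_t$ has bounded moments, and by neutrality
\begin{equation}\label{eq:sigma}
\sigma=\ee^{\mom^2/2t}\int\E\,U_t^{0,(2)}(W_t;0,y)\,\frac{\cos(\mom y^1)-1}{\mom^2}\,t^2\,\dd y .
\end{equation}
By \eqref{eq:telescope} the bound extends to all $t\ge1$.

The same argument works with $(N-1,\ell/2,2p)$ in place of $(N,\ell,p)$. In that weaker seminorm, \eqref{eq:Bkernel} bounds $tB_t(A,U)$ by $C\tn A_t\tn U_t$. This proves (i).

If $\pi_sU=0$, then \eqref{eq:telescope} shows that $g_1+\dots+g_i=O(M^{-i/4}\tn U_s)$. Therefore
\begin{equation}\label{eq:contraction}
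\tn{\cL_{t,s}U}_t\lesssim(t/s)^{1/4}\tn U_s\qquad\text{if }\pi_sU=0 .
\end{equation}
In (ii), \eqref{eq:exact} shows that $r$ solves \eqref{eq:lin} with
\[
S=B(A,P\pi U)-P\pi B(A,U).
\]
By (i) and \eqref{eq:force}, $u\tn{S_u}_u\lesssim\varepsilon\tn{U_u}_u$. As $\pi r=0$, we may insert \eqref{eq:contraction} into \eqref{eq:reduce1}. For a fixed large $M'$ and small $\varepsilon_0$ this gives
\[
\tn{r_u}_u\le\tfrac12\tn{r_{M'u}}_{M'u}+C\varepsilon\sup_{u'\in[u,M'u]}\tn{U_{u'}}_{u'} .
\]
Iteration and Lemma~\ref{lem:transport}(b) prove (ii).
\end{proof}

\subsection{The second-order coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:crit}(iii)]
We may assume that $t$ is large. The functional
\[
B_t(\bc_t,\bc_t)=\alpha^2\beta^2\sw_t^2\iint\dot G_t(x-y)\sin\beta\varphi(x)\sin\beta\varphi(y)
\]
contains only the charges $0$ and $\pm2$, so its $z$-component vanishes. Its $\sigma$-component is
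\[
-\frac{\alpha^2\beta^4}2\int\dot G_t(x)\,\ee^{\beta^2G_t(x)}\,\frac{2(1-\cos\mom x^1)}{\mom^2}\,\dd x .
\]
The region $|x|>t^{-1/3}$ is negligible. Elsewhere, put $\varsigma=t|x|^2/4$ and $\operatorname{Ein}(\varsigma)=\int_0^\varsigma(1-\ee^{-u})\,\dd u/u$. The explicit heat kernel gives
\[
\beta^2(G_t(0)-G_t(x))=2\operatorname{Ein}(\varsigma)+O(|x|^2\log t).
\]
So, up to a factor $1+O(t^{-1/2})$, the integral equals
\[
\frac{\sw_t^2}{t^3}\int_0^\infty2\varsigma\,\ee^{-\varsigma}\ee^{-2\operatorname{Ein}(\varsigma)}\dd\varsigma
=\frac{\sw_t^2}{t^3}\Big[\varsigma^2\ee^{-2\operatorname{Ein}(\varsigma)}\Big]_0^\infty=\frac{\sw_t^2}{t^3}\,\ee^{-2\gamma}.
\]
By the choice of $\alpha$, the $\sigma$-component is $-2t^{-1}(1+O(t^{-1/2}))$.

The functional $B_t(\bc_t,\bk)=\alpha\beta\sw_t\jp{\sin\beta\varphi,-\Delta\dot G_t\varphi}$ has no neutral part. By Gaussian integration by parts, its $z$-component is
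\[
-\beta^2(-\Delta\dot G_tG_t)(0)=-\frac{\beta^2}{t^2}\Big(\frac t{8\pi}+O(\log t)\Big)=-\frac1t\big(1+O(t^{-1/2})\big).
\]
Finally, $B_t(\bk,\bk)=\jp{\Delta\varphi,\dot G_t\Delta\varphi}$ is neutral, and its $\sigma$-component is $O(t^{-2})$.
\end{proof}

\section{The critical model on the plane}\label{sec:plane}

Let $\mathsf H=L^2(\R^2,\jp y_1^{-8}\dd y)$. For $t<t_0$ we use the operator $J_{t_0}$, and the kernels and seminorms of scale $t_0$. On the plane, solutions of \eqref{eq:SDE} are understood to have $J_t^{-1}X_t$ locally bounded in $\mathsf H$. We couple the noises by periodizing the restriction of one white noise to $[-R/2,R/2]^2$. Then $J_t^{-1}W_t$ on the torus converges to its planar counterpart in $L^2(\mathbb P;\mathsf H)$.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
In Steps 1--3 we take the negative sign. The other follows by the shift $\pi/\beta$.

\emph{Step 1: bounds down to $t=0$.} Since $m>0$, the kernel of $J_{t_0}^{-2}\dot G_u$ decays faster than any power, uniformly in $u\le t_0$. As in Lemma~\ref{lem:transport}(d),
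\[
\nn{V_t}_{t_0}\le\nn{V_{t_0}}_{t_0}+C\int_t^{t_0}\nn{V_u}_{t_0}^2\dd u .
\]
For small $\omega_0$ this gives $\nn{V_t}_{t_0}\le C\omega_0$ on $[0,t_0]$, uniformly in $T$ and $R$. By Duhamel's formula and \eqref{eq:force}, the force of $V_0-\cL_{0,t_0}V_{t_0}$ at constant fields is $O(\omega_0^2)$. Hence
\begin{equation}\label{eq:sin}
\text{the coefficient of $\sin\beta c$ in $\D V_0(c)[j_{1,0}]$ is }\ \alpha\beta z_{t_0}+O(\omega_0^2)\gtrsim\omega_0 .
\end{equation}

\emph{Step 2: limit points.} Take any sequence $T,R\to\infty$. The bounds on $\nn{V_t}_t$ make $V_t^{(1)}(J_t\psi;x)$ equi-Lipschitz in periodic $\psi$ for the norm of $\mathsf H$. It is also locally equicontinuous in $x$, by translation invariance, and in $t$, by the differentiated flow equation. Periodic functions become dense in $\mathsf H$ as $R\to\infty$.

By the Arzel\`a--Ascoli theorem, along a subsequence $V_t^{(1)}(J_t\psi_R;x)$ converges whenever periodic $\psi_R$ converge in $\mathsf H$. As $N+3$ derivatives are bounded, the kernels of orders up to $N+2$ converge too. Each limit kernel is the derivative of the preceding one. The limits obey the same bounds and symmetries. By dominated convergence they also obey the derivatives of \eqref{eq:flow} of orders $1,\dots,N$.

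Define $\pi_t$ on the plane by letting $\mom\to0$ in \eqref{eq:sigma}. Then the couplings converge as well. So for $t\ge t_0$ every limit point satisfies \eqref{eq:omega} and
\[
\nn{V_t}_t\le K\omega_t,\qquad\tn{r_t}_t\lesssim K^2\omega_t^2,\qquad|v_t|\lesssim\tau_t\omega_t .
\]
Here $\nn\cdot_t$ is restricted to orders up to $N+2$, which is more than the linear estimates use.

\emph{Step 3: uniqueness of the limit.} The proof of Proposition~\ref{prop:crit} uses only the kernels of a functional, never its value, and its constants do not depend on $R$. It applies on the plane once the diffusion and \eqref{eq:ito} are justified. On $[0,t_0]$ we work in the Hilbert space $J_{t_0}\mathsf H$, and on an interval $[u,3u/2]$ with $u\ge t_0$ we work in $J_u\mathsf H$. There the noise has trace-class covariance and the drift is globally Lipschitz. The functionals in \eqref{eq:ito} are $C^1$ in time and $C^2$ in the field, with polynomial bounds. So the standard existence theorem and It\^o formula in Hilbert space \cite{DZ} apply.

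Consequently \eqref{eq:compare} holds for any two limit points and every $s$. They therefore agree for $t\ge t_0$, and by Gr\"onwall's lemma, as in Lemma~\ref{lem:transport}(b), also for $t<t_0$. Thus the whole family converges. The image of the limit under a rotation or reflection has all the properties listed in Step~2, including invariance under the rotation by $\pi/2$. Hence it equals the limit.

\emph{Step 4: the equation and the measure.} The Lipschitz bound gives a unique strong solution $X$ of \eqref{eq:SDE}, and its law is Euclidean invariant.

Let $\Pi_R$ be restriction to $[-R/2,R/2]^2$ followed by periodic extension. It is uniformly bounded on $\mathsf H$ and tends strongly to the identity. The torus drifts are uniformly Lipschitz. Evaluated at $J_t\Pi_R\psi$, they converge in $J_t\mathsf H$ to the planar drift at $J_t\psi$. Gr\"onwall's lemma then shows that the torus solutions converge to $X_t$ in probability, for each $t$.

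The only volume-dependent input in Lemma~\ref{lem:tail} was the bound on $\E[X_{t_0}]_{t_0,x}^2$. This bound is now uniform, by Step~1, \eqref{eq:force} and Gr\"onwall's lemma. As in Theorem~\ref{thm:main}(ii), the regularized measures converge to $\operatorname{Law}(X_\infty)$.

Finally, \eqref{eq:laplace} passes to the limit, with
\[
V_0(h)=\int_0^1(1-\vartheta)\,\D^2V_0(\vartheta h)[h,h]\,\dd\vartheta .
\]
If the limit measure were Gaussian, the third derivative of $V_0$ would vanish on a dense subset of $J_{t_0}\mathsf H$, and hence everywhere. The force at constant fields would then be affine, periodic and odd, hence zero. This contradicts \eqref{eq:sin}.
\end{proof}

\end{document}
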